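\documentclass[12pt]{amsart}

\usepackage{amsthm,amsmath,amssymb}
\usepackage{enumitem}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{prb}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}

\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Cay}{\operatorname{Cay}}
\newcommand{\YY}{\mathbb{Y}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}

\begin{document}

\title{Orbit blocking and Morse elements in finitely presented groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Using an analogue of orbit-blocking words, we construct a finitely presented group that has a Morse element but is neither virtually cyclic nor acylindrically hyperbolic.
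The group can even be chosen uniformly perfect.
The construction also gives a finitely presented acylindrically hyperbolic group whose automorphism group is not acylindrically hyperbolic.
\end{abstract}

\maketitle

\section{Introduction}

An element $z$ of infinite order in a finitely generated group is {\it Morse} if $\langle z\rangle$ is undistorted and every quasi-geodesic with endpoints on $\langle z\rangle$ stays within a distance of $\langle z\rangle$ that depends only on its quasi-geodesic constants.
A group is {\it acylindrically hyperbolic} if it has a non-elementary acylindrical action on a hyperbolic space \cite{Osin16}.

Every finitely generated acylindrically hyperbolic group has Morse elements \cite{Sisto}.
The converse fails, even if virtually cyclic groups are set aside, but the known counterexamples are infinitely presented; see Section \ref{Back}.
To the best of our knowledge, it has been an open problem whether a {\it finitely presented} group with a Morse element must be virtually cyclic or acylindrically hyperbolic.
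We show that the answer is negative (Theorem \ref{main}).

Our notion of blocking is modeled on the theorem of Koch-Hyde, O'Connor, Olive and Shpilrain \cite{KOOS} that the automorphic orbit of any element $w$ of a free group of finite rank is {\it blocked}: some word occurs in no cyclically reduced image of $w$.
They first replace an automorphism by a shortest representative, so that images of generators omit a fixed word $v$.
Then they count: a product of $\ell$ pieces that omit $v$ cannot contain $\ell+1$ disjoint copies of $v$.

We consider an analogous blocking property for a group $Q$ acting on a group $G$.
We arrange that a single word, a fixed power of an element $z$, is omitted by all but finitely many members of every $Q$-orbit.
A similar count then shows that a path in $G\rtimes Q$ that stays far from $\langle z\rangle$ advances along $\langle z\rangle$ very slowly, so $z$ is Morse.
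When $Q$ has a non-abelian free subgroup, this strong form of blocking is compatible with every element of $G$ being a product of two commutators in $G\rtimes Q$, which rules out acylindrical hyperbolicity.

In Section \ref{free}, we build such an action on an infinitely generated free product.
In Section \ref{embed}, we embed this free product in a finitely presented group and keep the orbits blocked.
In Section \ref{quot}, we remove the extra generators by small cancellation.
The main result is deduced in Section \ref{morse}.

In Section \ref{aut}, we apply the construction to automorphism groups and obtain finitely presented counterexamples to a question of Genevois \cite[Question 1.1]{Gen} and a question of Fournier-Facio and Wade \cite[Question 6.1]{FFW}.

\section{Background}\label{Back}

Olshanskii, Osin and Sapir \cite{OOS} constructed finitely generated non-abelian torsion-free groups in which all proper subgroups are cyclic and all non-trivial elements are Morse.
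These groups have no non-abelian free subgroups, so they are not acylindrically hyperbolic.
They are lacunary hyperbolic, and a finitely presented lacunary hyperbolic group is hyperbolic (see the appendix to \cite{OOS}).
Thus no finitely presented example exists in that class.

We will use four known results.
The first is Higman's embedding theorem \cite{Higman}: a countable group with a recursively enumerable presentation embeds in a finitely presented group, with computable images of the generators.

The second is due to Bestvina, Bromberg and Fujiwara.
Here and below we write $d_Y(S,S')=\diam(\pi_Y(S)\cup\pi_Y(S'))$.

\begin{thm}[{\cite[Theorems A and B, and the distance formula in Section 4]{BBF}}]\label{bbf}
Let $\YY$ be a family of trees, with non-empty subsets $\pi_Y(Y')\subseteq Y$ given for $Y'\ne Y$.
Suppose that, for some $\theta$, these subsets have diameter at most $\theta$, that $d_Y(Y',Y'')>\theta$ implies $d_{Y'}(Y,Y'')\le\theta$, and that for all $Y',Y''$ only finitely many $Y$ have $d_Y(Y',Y'')>\theta$.

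Then adding edges of a fixed length to $\bigsqcup Y$ produces a hyperbolic space, invariant under any group that preserves the data.
Each $Y$ is isometrically embedded in it, and the nearest point projection of $Y'$ to $Y$ is uniformly close to $\pi_Y(Y')$.
For any given threshold, the space can be chosen so that $d(x,y)$ is bounded by an affine function of the sum of those $d_Y(x,y)$ that exceed the threshold.
\end{thm}

The third is Olshanskii's version of Greendlinger's lemma \cite{Ol}, in the form given by Osin.
The generating set $\cA$ may be infinite.

\begin{thm}[{\cite[Lemma 4.4]{Osin10}}]\label{green}
Let $\Cay(H,\cA)$ be hyperbolic.
For all quasi-geodesic constants and all $\mu\in(0,1/16]$ there are $\varepsilon$ and $L_0$ with the following property.
Let $\mathcal W$ be a set of words of length $L\ge L_0$, quasi-geodesic with these constants and closed under inversion and cyclic shifts.
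Suppose that prefixes $U,U'$ of words $W,W'\in\mathcal W$ are shorter than $\mu L$ whenever $U'=aUb$ and $W'\ne aWa^{-1}$ in $H$ for some $a,b$ of length at most $\varepsilon$.

Then a geodesic from $1$ to a non-trivial element of the normal closure of $\mathcal W$ passes within $\varepsilon$ of both ends of a path labeled by a prefix, of length more than $(1-13\mu)L$, of a word in $\mathcal W$.
\end{thm}

The fourth builds on the quasimorphisms of Bestvina and Fujiwara \cite{BF}.

\begin{thm}[\cite{FFW}]\label{qm}
If $G$ is an infinite normal subgroup of an acylindrically hyperbolic group $\Gamma$, then some homogeneous quasimorphism on $\Gamma$ is unbounded on $G$.
\end{thm}

A homogeneous quasimorphism is bounded on commutators.
So in this situation, not every element of $G$ is a product of two commutators in $\Gamma$.

Two further ideas are borrowed.
Section \ref{free} uses a non-commutative form of the Ponzi schemes of Block and Weinberger \cite{BW}.
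Removing generators by equating them with long words, as in Section \ref{quot}, is a technique of \cite{Ol,Osin10,Hull}.

\section{Blocking orbits in a free product}\label{free}

Fix a finitely presented group $Q$ with elements $\alpha,\beta$ that generate a free group of rank 2.
Let $E$ be the free group on $c_1,c_2$, and let $Z=\langle z\rangle$ be infinite cyclic.

Suppose that $Q$ acts on a group $U$ containing $E$ and $Z$, and fixes $E$ pointwise.
Let $\YY$ be the set of left cosets of $E$ and of $Z$ in $U$, each with the metric of its Cayley tree.
Suppose we have non-empty sets $\pi_Y(x)\subseteq Y$, for $Y\in\YY$ and $x\in U$, such that $\pi_{gY}(gx)=g\pi_Y(x)$, and $\pi_Y(x)=\{x\}$ if $x\in Y$.

\begin{dfn}
Call $S\subseteq U$ \textit{blocked} if the numbers $d_Y(1,s)$, for $Y\in\YY$ and $s\in S$, are bounded.
Call the maps $\pi_Y$ a \textit{blocking structure} if there is a constant $\theta$ such that:
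\begin{enumerate}[label=(B\arabic*)]
\item $\diam\pi_Y(Y')\le\theta$ for distinct $Y,Y'\in\YY$;
\item $\min\{d_Y(x,Y'),d_{Y'}(x,Y)\}\le\theta$ for distinct $Y,Y'\in\YY$ and all $x\in U$;
\item every $Q$-orbit in $U$ is blocked;
\item for every $r\in U$, the family $\{q^{-1}(Y): q\in Q,\ Y\in\YY,\ d_Y(1,q(r))>\theta\}$ of subsets of $U$ is finite.
\end{enumerate}
\end{dfn}

By the triangle inequality, a product of finitely many blocked sets is blocked.

Let $N=Q*\mathbb Z$, with $Q$ acting by conjugation, and let $F_0=N*E$.
Let $k$ run over the non-empty words in a finite generating set of $F_0$, and let $q$ run over $Q$.
Put
\[
F=\big\langle F_0,\ z_q,\ x_{k,q},\ y_{k,q}\ \big|\ q(k)=x_{k,q}^{-1}\,x_{k,q\alpha}\,y_{k,q}^{-1}\,y_{k,q\beta}\big\rangle,\qquad z=z_1.
\]
The action of $Q$ extends to $F$ by left multiplication on the index $q$.
With $x=x_{k,1}$ and $y=y_{k,1}$, we have
\begin{equation}\label{twocomm}
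k=x^{-1}\alpha(x)\cdot y^{-1}\beta(y).
\end{equation}

Consider a free product of $N$ and a free group whose basis contains $c_1,c_2,z$.
Its {\it letters} are the non-trivial elements of $N$ together with the basis elements and their inverses.
Call $c_1^{\pm1},c_2^{\pm1},z^{\pm1}$ {\it special}, and let $\|g\|$ be the number of special letters in the reduced word for $g$.
A {\it run} is a maximal subword over $c_1^{\pm1},c_2^{\pm1}$ or over $z^{\pm1}$.
Let $\pi_Y$ be the nearest point projection in the Cayley graph with respect to all letters.
Then (B1) and (B2) hold with $\theta=0$, and $d_Y(1,g)$ is the length of the run that the reduced word for $g$ traces in $Y$.
So here a set is blocked exactly when its words have runs of bounded length.

\begin{lem}\label{ponzi}
The group $F$ is the free product of $N$ and a free group with a basis containing $c_1,c_2$ and all $z_q$, for which the nearest point projections form a blocking structure.
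Moreover, $\|x_{k,q}\|$ and $\|y_{k,q}\|$ are at most the length of $k$.
\end{lem}

\begin{proof}
Fix $k$, of length $m$.
View its relations as vertices, and each generator $x_{k,q}$ or $y_{k,q}$ as an edge joining the two relations in which it occurs.
This gives a forest of 4-regular trees.
In each tree, choose a root edge, declare it a new letter, and process the vertices outward from it.
Every edge will be expressed by a word $\lambda\sigma\mu$.
Here $\sigma$ is a possibly empty subword of some $q(k)^{\pm1}$, and $\lambda,\mu$ are words in new letters, none of which occurs twice in $\lambda\mu$, even with opposite signs.

Write the relation at a vertex as $q(k)=e_1e_2e_3e_4$.
Exactly one $e_i$ already has a word, say $a=\lambda\sigma\mu$.
Assume that $i\le2$; otherwise invert the relation.
If $\sigma$ has at least two letters, write $a=a'a''$ by cutting between two of them.
If not, put $a'=a$ and $a''=1$.
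Introduce new letters $u=a''e_{i+1}$ and $v=e_ie_{i+1}e_{i+2}$.
Then
\[
e_{i+1}=(a'')^{-1}u,\qquad e_{i+2}=u^{-1}(a')^{-1}v,
\]
and the remaining edge equals $v^{-1}q(k)$ if $i=1$, or $q(k)v^{-1}$ if $i=2$.
These Tietze transformations replace three generators and one relation by two free generators.
Doing this at all vertices gives the free product decomposition and the bound on $\|\cdot\|$, and hence (B3).

To prove (B4), call $e_{i+1}$ and $e_{i+2}$ {\it heirs} of $e_i$.
Give the remaining edge, and each root edge, {\it age} 0, and make an heir one unit older than $e_i$.
We need two observations.
First, if an edge has age greater than $m$, then its $\sigma$ has at most one letter.
Second, by induction on age, each letter in the word of an edge of bounded age at the vertex $q$ lies in $q(S)$, for a finite set $S\subset F$ independent of $q$.

Now fix $r\in F$, written in the original generators.
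Say that an element is {\it near} $q$ if it lies in $q(S)$, for a sufficiently large finite set $S$ depending only on $r$.
The edges used by $r$ lie in finitely many of our trees.
In each of these, choose a finite subtree $B$ to which they are all incident.
Every edge incident to $qB$ descends, through a chain of heirs, either from an edge of age 0 incident to $qB$ or from the edge by which the process enters $qB$.
Let $a$ be the word of the latter edge.
If this edge has age at most $m$, then all letters in the words of these edges are near $q$.
Otherwise, call $a$ {\it old}.
Then $a''=1$ at each step along the chains that start with $a$, so all letters $u,v$ introduced in $qB$ are near $q$.
They differ from the new letters in $a$, and $a$ itself is near $q$.

Thus $q(r)$ is a product of boundedly many factors, each of which is a letter near $q$, an old word, or the inverse of an old word.
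Call an old word $\lambda\sigma\mu$ {\it sealed} if $\lambda$ and $\mu$ are both non-empty.
Its first and last letters are different new letters that occur in no other kind of factor.
So after pairs $aa^{-1}$ and $a^{-1}a$ have been canceled, nothing cancels at its ends, and its $\sigma$ gives a run of length at most 1.
Every other special letter of $q(r)$ is the first or last letter of its factor.
Its position is therefore a product of boundedly many elements near $q$.
Consequently, a coset $Y$ of $E$ with $d_Y(1,q(r))>1$ contains an element near $q$, which leaves finitely many possibilities for $q^{-1}(Y)$.

Finally, the letter $z$ occurs in $q(r)$ for only finitely many $q$.
This proves (B4) with $\theta=1$.
\end{proof}

Next we cut the relations of $F$ into triangles.

\begin{lem}\label{tri}
The group $F$ embeds $Q$-equivariantly in a group $F^+$ that has a blocking structure and a presentation with the following properties.
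\begin{enumerate}[label={\rm(\alph*)}]
\item The generators are of three types. The relators have the form $s_1(\tau)s_2(\tau)s_3(\tau)$, where $s_j(\tau)$ has type $j$, and every generator occurs in a relator.
\item The group $Q$ freely permutes the generators of each type and the indices $\tau$. The presentation and this action are effectively enumerable.
\item The elements $s_1(\tau),s_2(\tau)$ freely generate a subgroup $C_\tau$, and $N\cup\bigcup_\tau C_\tau$ is blocked.
\end{enumerate}
\end{lem}

\begin{proof}
Let $s$ run over the generators of $F_0$ and the elements $z$, $x_{k,1}$, $y_{k,1}$.
Form the Cayley graph of $F$ with one generator $q(s)$ for each pair $(q,s)$.
For each closed edge path $\omega$ at 1 and each $q\in Q$, attach a free $F$-orbit of faces along the translates of $q\omega$.
This gives a simply connected complex $\cK$ with an action of $F\rtimes Q$.
We subdivide $\cK$ invariantly and assign to each vertex $u$ a value $\phi(u)\in F$, extending the identity on the original vertices.
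The map $\phi$ will commute with $F$, though not with $Q$.

Lemma \ref{ponzi} gives an explicit $n(s)\ge1$ with $\|q(s)\|\le n(s)$ for all $q$.
Divide each edge $(q,s)$ into $n(s)$ edges.
Choose values along the reduced word for $q(s)$ so that consecutive values $g,g'$ satisfy $\|g^{-1}g'\|\le1$.

Now take a face with $m$ boundary vertices, translated so that their values are $g_0=1,g_1,\dots,g_{m-1}$.
Subdivide it by $m$ radii and $m$ concentric circles, the $m$th circle being the boundary.
Give the center the value 1.
Give the $i$th vertex of the $j$th circle the longest prefix of $g_i$ with at most $j$ special letters.
Adjacent values $g,g'$ still satisfy $\|g^{-1}g'\|\le1$, as one sees by removing the longest common prefix of $g_i$ and $g_{i+1}$.

Finally, subdivide barycentrically, giving each new vertex the value of a vertex of the cell that it subdivides.
Adjacent values now satisfy $\|g^{-1}g'\|\le2$.
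Every value was chosen on a geodesic between earlier values in the same original cell.
So for each vertex $u$ there is a finite set $S_u\subset F$, namely the vertex set of that cell, such that
\begin{equation}\label{span}
\pi_Y(\phi(qu))\ \text{lies in the subtree spanned by}\ \pi_Y(q(S_u))\quad\text{for all $q$ and $Y$.}
\end{equation}

Let $F^+$ be the fundamental group of $\cK/F$ with all its vertices identified.
Its edges and triangles, with the types given by the barycentric subdivision, form a presentation satisfying (a) and (b).
Note that the subdivision depends only on the numbers $n(s)$ and not on $\phi$.

We have $F^+=F*F(p_u)$, with one new letter $p_u$ for each vertex $u$ of $\cK/F$ other than the original vertex $o$.
Explicitly, put $p_o=1$. Then an edge from $u$ to $u'$ equals $p_u^{-1}g^{-1}g'p_{u'}$, where $g,g'$ are the values at the ends of a lift.
We use the nearest point projections for these letters.
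The group $C_\tau$ is generated by two elements $g_1p_1$ and $g_2p_2$, where $\|g_i\|\le2$ and $p_1,p_2$ are distinct letters not occurring in $g_1,g_2$.
In a reduced product of these two elements, $p_1$ and $p_2$ never cancel, so all runs have length at most 4.
This proves (c).

It remains to check (B3) and (B4).
For $u\ne o$, choose a lift $\tilde u$, and let $b_u=\phi(\tilde u)p_u$ be the element read along a path from 1 to $\tilde u$.
Then $F^+=F*F(b_u)$ and $q(b_u)=\phi(q\tilde u)p_{qu}$.
Write $r\in F^+$ in normal form with respect to the $b_u$, with syllables $f_i\in F$, and let $r_i$ be the prefix preceding $f_i$.
No letters $p_{qu}$ cancel in $q(r)$.
Its $i$th syllable therefore goes from $q(r_i)\phi(q\tilde u)$ to $q(r_if_i)\phi(q\tilde u')$, for two vertices $\tilde u,\tilde u'$ (possibly 1) independent of $q$.
By \eqref{span}, its run in a coset $q(r_i)Y$ has length at most $d_Y(q(g),q(g'))$ for some $g,g'$ in the finite set $S_{\tilde u}\cup f_iS_{\tilde u'}$.
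So both properties follow from Lemma \ref{ponzi}.
\end{proof}

\section{Blocking orbits in a finitely presented group}\label{embed}

Blocking structures survive gluing along blocked subgroups.

\begin{lem}\label{glue}
Let $V\rtimes Q$ act on a tree without inversions.
Suppose that $Q$ fixes a vertex $v$ whose stabilizer $U$ in $V$ has a blocking structure.
Let $\{e_i\}$ be a $Q$-invariant set of representatives of the $U$-orbits of edges at $v$, and suppose that the union of their stabilizers $C_i\le U$ is blocked.
\begin{enumerate}[label={\rm(\alph*)}]
\item The group $V$ has a blocking structure in which blocked subsets of $U$ remain blocked.
\item Suppose that $v$ is the only vertex of the star $\Sigma=\bigcup e_i$ in the orbit $Vv$.
If $D\le V$ is a subgroup such that $D\Sigma$ is connected and $D\cap U$ is blocked, then $D$ is blocked.
\end{enumerate}
\end{lem}

\begin{proof}
{\bf (a)} For $x\in U$, put $\gamma(x)=\{x\}$.
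For $x\in V\setminus U$, put $\gamma(x)=gC_i$, where $g\in U$ and $ge_i$ is the first edge of $[v,xv]$.
The map $\gamma$ commutes with $Q$ and with left multiplication by $U$.
For a coset $Y\subset U$ and $y\in V$, define $\pi_{yY}(x)=y\pi_Y(\gamma(y^{-1}x))$.
Say that $yY$ {\it sits at} $yv$.
Choose $b\ge\theta$ bounding the diameters of all $\pi_Y(gC_i)$ with $g\in U$.
Then:
\begin{itemize}
\item[$(*)$] If $Y$ sits at $v'$ and the vertices $Sv$ lie in one component of the complement of $v'$, then $\diam\pi_Y(S)\le b$.
\end{itemize}

For two cosets sitting at the same vertex, (B1) and (B2) are inherited from $U$, with constant $\theta+b$.
For cosets sitting at different vertices $v',v''$ they follow from $(*)$.
Indeed, any vertex is on the same side of $v'$ as $v''$, or on the same side of $v''$ as $v'$.
Blocked subsets of $U$ remain blocked by $(*)$.

Fix $r\in V$, and let $y_jv$ be the finitely many vertices of $[v,rv]$ in $Vv$.
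Choose $g_j\in\gamma(y_j^{-1})$ and $g_j'\in\gamma(y_j^{-1}r)$.
By $(*)$, we have $d_{Y'}(1,q(r))\le b$ unless $Y'=q(y_j)Y$ with $Y\subset U$.
In that case,
\[
d_{Y'}(1,q(r))\le d_Y(q(g_j),q(g_j'))+2b.
\]
So (B3) and (B4) hold with constant $\theta+2b$.

{\bf (b)} By $(*)$, only cosets sitting at vertices of the subtree $D\Sigma$ matter.
Such a vertex lies in $Dv$, so after translating by $D$ we may assume that it is $v$.
The edges of $D\Sigma$ at $v$ are the translates of the $e_i$ by $D\cap U$.
Hence $\gamma(D)\subseteq(D\cap U)\bigcup C_i$, and this set is blocked.
\end{proof}

\begin{prp}\label{fp}
The group $F$ embeds $Q$-equivariantly in a finitely presented group $H$ with a blocking structure.
Moreover, $H$ is generated by $N$ and finitely many elements fixed by $Q$.
\end{prp}

\begin{proof}
We apply Lemma \ref{glue} three times.
\medskip

\noindent{\bf Step 1.} We make all triangles conjugate.
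Let $M=\langle t_1,t_2,t_3\mid t_1t_2t_3\rangle$, and let $H_1$ be the HNN extension of $F^+*M$ with stable letters $l_\tau$ and relations $l_\tau t_jl_\tau^{-1}=s_j(\tau)$.
Let $Q$ fix $M$ pointwise and permute the $l_\tau$.
Then $H_1$ is the fundamental group of a graph of groups with vertex groups $F^+$ and $M$, one trivial edge group, and the edge groups $C_\tau$.
So $H_1$ has a blocking structure.

Let $A$ be the free group on the $l_\tau$.
Killing $F^+$ and $M$ retracts $H_1$ onto $A$, so $A\cap F^+=1$.
Each $l_\tau\Sigma$ meets the star $\Sigma$, so $A$ is blocked by Lemma \ref{glue}(b).
Put
\[
P_j=\langle l_\tau^{-1}l_{\tau'}: s_j(\tau)=s_j(\tau')\rangle\le A.
\]
Eliminating the generators of $F^+$ gives
\[
H_1=\langle A,M\mid [t_j,P_j]=1,\ j=1,2,3\rangle.
\]

\noindent{\bf Step 2.} We replace the $P_j$ by finitely generated groups.
The group $P_j\rtimes Q$ is generated by an enumerable subset of the recursively presented group $A\rtimes Q$.
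Hence it embeds effectively in a finitely presented group $\widehat P_j$, on which $Q$ acts by conjugation.
Let $H_2$ be obtained from $H_1$ by amalgamating $\widehat P_j\times\langle t_j\rangle$ along $P_j\times\langle t_j\rangle$, for $j=1,2,3$.
These edge groups lie in the blocked set $A\,C_\tau A$, for any one $\tau$.
So $H_2$ has a blocking structure.

Let $A_2$ be the amalgam of $A$ with the $\widehat P_j$ along the $P_j$.
Then
\[
H_2=\langle A_2,M\mid [t_j,\widehat P_j]=1,\ j=1,2,3\rangle.
\]
Killing $M$ retracts $H_2$ onto $A_2$ and shows that $A_2\cap H_1=A$.
Since $A_2$ is generated by elements fixing vertices of the star, it is blocked by Lemma \ref{glue}(b).
\medskip

\noindent{\bf Step 3.} Embed the recursively presented group $A_2\rtimes Q$ in a finitely presented group $\widehat A$ with generators $a_1,\dots,a_n$, and put $a_0=1$.
Let $B=\widehat A*\langle y\rangle$, with $Q\le\widehat A$ acting by conjugation.
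The subgroups $N_i=\langle Q,a_iy\rangle$ generate $B$, and there are $Q$-equivariant isomorphisms $\iota_i\colon N\to N_i$.
Put
\[
H=\langle H_2*_{A_2}B,\ h_0,\dots,h_n\mid h_igh_i^{-1}=\iota_i(g),\ g\in N\rangle,
\]
and let $Q$ fix the $h_i$.
The edge groups at the vertex group $H_2$ are $A_2$ and $N$, so $H$ has a blocking structure.

The group $H$ is presented by the generators and relations of $B$ and $M$, the letters $h_i$, and the relations $[t_j,\widehat P_j]=1$ and $h_igh_i^{-1}=\iota_i(g)$.
Since $\widehat P_j$ and $N$ are finitely generated, finitely many of these suffice.
Finally, $N$ and the $h_i$ generate a subgroup containing $B$, so together with $t_1,t_2$ they generate $H$.
\end{proof}

\section{Removing the extra generators}\label{quot}

Changing notation, let $h_1,\dots,h_m\in H\setminus E$ be elements fixed by $Q$ that generate $H$ together with $F_0$.

Properties (B1), (B2) and (B4) give the hypotheses of Theorem \ref{bbf}, with a larger constant.
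The action of $H$ on the resulting space is cobounded.
So that space is equivariantly quasi-isometric to a Cayley graph $X=\Cay(H,\cA)$, and we may assume that $\cA$ contains $c_1,c_2,z$ and the $h_i$.
Thus $X$ is hyperbolic, the cosets $Y\in\YY$ are uniformly quasi-isometrically embedded, and $\pi_Y$ agrees with the nearest point projection up to a bounded error.
By (B3), (B4) and the distance estimate, {\it every $Q$-orbit is bounded in $X$}.

Let $L$ be a large integer.
The constants hidden in $O(\cdot)$ below do not depend on $L$.
Choose reduced words $w_1,\dots,w_m\in E$ of length $L-1$ such that any word occurring in two different places in the $w_i^{\pm1}$ has length $O(\log L)$.
Random words have this property.
Let $\cR$ be the normal closure of the elements $\rho_i=w_ih_i^{-1}$, and put
\[
G=H/\cR.
\]
The group $G$ is finitely presented and is a quotient of $F_0$.
Since $Q$ fixes the $\rho_i$, it acts on $G$.
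We write $\bar x$ for the image of $x\in H$.

A {\it line} is a bi-infinite path in $X$ labeled by $\cdots\rho_i\rho_i\cdots$.
Its subpaths labeled by $w_i$ are its {\it segments}.
Translation along a line by one period is an element of $\cR$.
Consecutive segments lie in distinct cosets of $E$ and are joined by one edge, so by (B1) the backtracking between them is $O(1)$.
Hence, for large $L$, lines are quasi-geodesics with constants independent of $L$.
In particular, there is $\lambda>0$ such that points at distance $t$ along a line are at least $\lambda t-O(1)$ apart.
Fix $\eta\in(0,1/10)$ with $3\eta<\lambda(1-3\eta)$.

For a line $\ell$, let $d_\ell(x,y)$ be the distance along $\ell$ between the nearest point projections of $x$ and $y$, taking the largest value if there is a choice.
We use two standard facts, valid also for the cosets in $\YY$.
Passing to a subsegment of a geodesic $[x,y]$ increases $d_\ell$ by at most $O(1)$.
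There is $\kappa=O(1)$ such that if $d_\ell(x,y)\ge\kappa$, then $[x,y]$ passes within $\kappa$ of every point of $\ell$ between the two projections.

\begin{dfn}
Call a pair $(x,y)$ \textit{reduced} if $d_\ell(x,y)\le(1-3\eta)L$ for all lines $\ell$.
Call $y\in H$ \textit{reduced} if $(1,y)$ is.
\end{dfn}

\begin{lem}\label{sc}
The following hold for all large $L$.
\begin{enumerate}[label={\rm(\alph*)}]
\item Projections between distinct lines, and between a line and a coset of $Z$, have diameter at most $\Delta=O(\log L)$.
\item If $x\ne y$ and $\bar x=\bar y$, then $d_\ell(x,y)\ge(1-\eta)L$ for some line $\ell$.
\item If $d_\ell(x,y)>(1-3\eta)L$, then translating $y$ by one period along $\ell$, in the appropriate direction, decreases $d(x,y)$.
\end{enumerate}
\end{lem}

\begin{proof}
Fix $\varepsilon$.
Suppose that a subpath of a line, of length a large multiple of $\log L$, stays within $\varepsilon$ of a line.
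Then a definite fraction of it lies in one segment and stays close to one segment of the second line.
By (B1), both segments lie in the same coset of $E$.
This coset is a tree, so the segments share a long subpath.
By the choice of the $w_i$ they coincide, and so do the lines.
Likewise, by (B1), such a subpath cannot stay close to a coset of $Z$.
This proves (a).
It also verifies the hypothesis of Theorem \ref{green} for the cyclic shifts of the $\rho_i^{\pm1}$, for any fixed $\mu$.
Taking $13\mu<\eta/2$ gives (b).

For (c), let $p,p'$ be the projections of $x,y$, at distance $t$ along $\ell$.
Then $d(x,y)=d(x,p)+d(p,p')+d(p',y)+O(1)$.
Move $p'$ and $y$ by one period toward $p$.
If $t\ge L$, the middle term drops by at least $\lambda L-O(1)$.
If $t<L$, it drops from at least $\lambda(1-3\eta)L-O(1)$ to at most $3\eta L$.
\end{proof}

We now fix $L$, large enough for Lemma \ref{sc} and for the estimates below.
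The next lemma says that a whole orbit can be reduced using finitely many representatives.

\begin{lem}\label{finite}
For every $r\in H$ there is a finite set $D(r)\subset r\cR$ such that, for each $q\in Q$, the element $q(r')$ is reduced for some $r'\in D(r)$.
\end{lem}

\begin{proof}
Suppose that $d_\ell(1,q(r))>(1-3\eta)L$.
Then $[1,q(r)]$ follows at least $L/3$ edges of one segment of $\ell$, say the one from $p$ to $pw_i$.
So $d_{pE}(1,q(r))\ge L/3-O(1)>\theta$.
By (B4), $pE=q(g)E$ with $g$ in a finite set depending only on $r$.
In this coset, $p$ is within $L+d_{pE}(1,q(r))+O(1)$ of $\pi_{pE}(1)$, and $q(g)$ is within $d_{pE}(1,q(g))$ of it.
By (B3), both bounds are uniform in $q$.
Hence $p=q(g)e=q(ge)$ with $e$ in a finite subset of $E$.

The translation in Lemma \ref{sc}(c) therefore replaces $q(r)$ by the shorter element $q(r_1)$, where
\[
r_1=(ge)\rho_i^{\pm1}(ge)^{-1}r
\]
belongs to a finite set depending only on $r$.
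Repeat this with $r_1$, and so on.
The process stops after at most $\sup_q d(1,q(r))<\infty$ steps, so only finitely many elements arise.
\end{proof}

For $g\in G$, choose a preimage $x\in H$ as close to $Z$ as possible, and a point $z^j$ nearest to $x$.
Put $f(g)=j$.
By Lemma \ref{sc}(a) and (b), $Z$ embeds in $G$, so $f(\bar z^j)=j$.

\begin{lem}\label{key}
There is a constant $K$ such that, for every $g\in G$ and every reduced $y\in H$, some preimage $u$ of $g$ satisfies
\[
|f(g\bar y)-f(g)|\le d_Z(u,uy)+K.
\]
\end{lem}

\begin{proof}
Let $x,x'$ be the chosen preimages of $g,g\bar y$, and let $a,a'\in Z$ be the chosen nearest points.
By Lemma \ref{sc}(c), the pairs $(a,x)$ and $(a',x')$ are reduced.

We first find a convenient preimage of $g\bar y$.
Consider vertices $s\in[a,x]$ and $t\in[x,xy]$, an element $n\in\cR$ and a line $\ell$, such that $s$ and $nt$ are within $\kappa$ of $\ell$.
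One possibility is $s=t=x$ and $n=1$.
Make a choice that minimizes $d(a,s)+d(t,xy)$.
Multiplying $n$ by a translation along $\ell$, we may assume that $d_\ell(s,nt)\le L/2+O(1)$.
Put $u=nx$ and $v=uy$.
For any line $\ell'$,
\[
d_{\ell'}(a,v)\le d_{\ell'}(a,s)+d_{\ell'}(s,nt)+d_{\ell'}(nt,v).
\]
The two outer terms are at most $(1-3\eta)L+O(1)$.
If the first exceeds a suitable constant, then a vertex of $[a,s]$ other than $s$ is within $\kappa$ of $\ell'$, and similarly for the third.
So if $\ell'=\ell$, minimality forces both outer terms to be $O(1)$.
If $\ell'\ne\ell$, it forces one of them to be $O(1)$, while the middle term is at most $\Delta+O(1)$.
In either case,
\begin{equation}\label{almost}
d_{\ell'}(a,v)\le(1-2\eta)L.
\end{equation}
Since $a$ is a point of $Z$ nearest to $s$, the same three-term estimate for $Z$ gives
\begin{equation}\label{zbound}
d_Z(a,v)\le d_Z(u,uy)+\Delta+O(1).
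\end{equation}

It remains to bound $d_Z(v,x')$, and we may assume that $v\ne x'$.
By Lemma \ref{sc}(b), some line $\ell'$ has $d_{\ell'}(v,x')\ge(1-\eta)L$.
Let $b\in Z$ be nearest to $v$.
The points $a,a',b$ project within $\Delta$ of each other on $\ell'$.
So \eqref{almost} gives $d_{\ell'}(a',x')\ge\eta L-\Delta$.
Since $(a',x')$ is reduced, we also get $d_{\ell'}(b,v)\ge2\eta L-\Delta$.
Hence both $[a',x']$ and $[b,v]$ pass within $\kappa$ of $\ell'$.
It follows that $a'$ and $b$ are both within $O(1)$ of the projection of $\ell'$ to $Z$.
Thus $d_Z(v,x')\le\Delta+O(1)$, and \eqref{zbound} completes the proof.
\end{proof}

\begin{lem}\label{ah}
The group $G$ is acylindrically hyperbolic.
\end{lem}

\begin{proof}
We first show that $\bar X=\Cay(G,\cA)$ is hyperbolic.
Let $X$ be $\delta$-hyperbolic, and take a non-empty word that is trivial in $G$.
We claim that it has a subword of bounded length that is not geodesic in $\bar X$.
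We may assume that the word is an $(8\delta+1)$-local geodesic in $X$.
Then it is a quasi-geodesic, it is uniformly close to a geodesic, and it is non-trivial in $H$ \cite[III.H.1.13]{BH}.
By Lemma \ref{sc}(b), it passes within $O(1)$ of the ends of a subpath of a line, of length between $(1-\eta)L$ and $L$.
The corresponding subword has length between $\lambda(1-\eta)L-O(1)$ and $O(L)$, and it equals in $G$ a word of length at most $\eta L+O(1)$.
This proves the claim.
So $\bar X$ satisfies a linear isoperimetric inequality with respect to loops of bounded length, and is hyperbolic \cite[III.H.2.9]{BH}.

Lemma \ref{key} with $y\in\cA^{\pm1}$ shows that $f$ is Lipschitz on $\bar X$.
Hence $\bar z$ is loxodromic.
Fix $\varepsilon$, take $j$ large, and suppose that $g$ moves both 1 and $\bar z^j$ by at most $\varepsilon$.
Then $|f(g\bar z^j)-f(g)|$ is large.
As $z^j$ is reduced, Lemma \ref{key} gives a preimage $u$ of $g$ with $d_Z(u,uz^j)>\theta$.
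By (B1), $u\in Z$, which leaves finitely many $g$.
Thus $\bar z$ satisfies the WPD condition.

Finally, for $j\ne0$ the elements $c_1z^jc_1^{-1}z^{\pm j}$ are non-trivial in $H$, and they are not in $\cR$ by Lemma \ref{sc}(a) and (b).
So no $\langle\bar z^j\rangle$ with $j\ne0$ is normal in $G$, and $G$ is not virtually cyclic.
Such a group, with a loxodromic WPD element, is acylindrically hyperbolic \cite[Theorem 1.2]{Osin16}.
\end{proof}

\section{Morse elements}\label{morse}

We can now carry out the count described in the introduction.

\begin{thm}\label{main}
There is a finitely presented group $\Gamma$ that has a Morse element and is neither virtually cyclic nor acylindrically hyperbolic.
It can be chosen so that every element is a product of boundedly many commutators.
\end{thm}

\begin{proof}
Let $\Gamma=G\rtimes Q$.
It is finitely presented because $G$ and $Q$ are, and it contains a free group of rank 2.
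Since $G$ is a quotient of $F_0$, equation \eqref{twocomm} shows that every element of $G$ is a product of two commutators in $\Gamma$.
As $G$ is infinite, $\Gamma$ is not acylindrically hyperbolic, by Theorem \ref{qm}.
If we take $Q=SL_3(\mathbb Z)$, in which every element is a product of boundedly many commutators \cite{CK}, then the same is true of $\Gamma$.

We show that $\bar z$ is Morse.
Fix a finite generating set of $\Gamma$ containing $\bar z$, and extend $f$ to $\Gamma$ by $f(gq)=f(g)$.
Fix $\gamma=\bar rq'\in\Gamma$.
For any $gq\in\Gamma$, choose $r'\in D(r)$ with $q(r')$ reduced.
Since $gq\gamma=g\,q(\bar r)\,qq'$, Lemma \ref{key} gives a preimage $u$ of $g$ such that
\[
|f(gq\gamma)-f(gq)|\le d_Y(1,q(r'))+K,\qquad Y=u^{-1}Z.
\]
By (B3), the right side is bounded in terms of $\gamma$.
So $f$ is $C$-Lipschitz on $\Gamma$ for some $C$, and $\langle\bar z\rangle$ is undistorted.

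Suppose that the left side exceeds $K'=K+\theta$.
By (B4), $q^{-1}(Y)$ belongs to a finite family depending only on $\gamma$.
It is a left coset of $\langle z_{q^{-1}}\rangle$, so it determines $q$ and $Y$.
Thus $gq$ lies in one of finitely many right cosets of $\langle\bar z\rangle$.
We conclude that for each $R$ there is $D$ such that, for $\xi,\xi'\in\Gamma$,
\begin{equation}\label{slow}
d(\xi,\langle\bar z\rangle)\ge D\ \text{ and }\ d(\xi,\xi')\le R\quad\Longrightarrow\quad|f(\xi)-f(\xi')|\le K'.
\end{equation}

Now take a quasi-geodesic with endpoints on $\langle\bar z\rangle$.
We may assume that it is an edge path, and that each subpath whose endpoints are $d$ apart has length at most $\nu d+\nu$.
Choose an integer $R\ge2\nu K'$, and let $D$ be as in \eqref{slow}.
Consider a subpath of length $T$ that stays at distance at least $D$ from $\langle\bar z\rangle$, with endpoints at distance $D$ from $\bar z^i$ and $\bar z^j$.
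It splits into at most $T/R+1$ pieces of length at most $R$, and each piece changes $f$ by at most $K'$.
Hence $|i-j|\le K'(T/R+1)+2CD$, and
\[
T\le\nu(|i-j|+2D)+\nu\le T/2+\nu(K'+2CD+2D+1).
\]
So $T$ is bounded in terms of $\nu$, and the quasi-geodesic stays within a bounded distance of $\langle\bar z\rangle$.
\end{proof}

In particular, all asymptotic cones of $\Gamma$ have cut points \cite{DMS}, while for $Q=SL_3(\mathbb Z)$ every quasimorphism on $\Gamma$ is bounded.

\section{Automorphism groups of acylindrically hyperbolic groups}\label{aut}

Genevois \cite[Question 1.1]{Gen} asked whether the automorphism group of a finitely generated acylindrically hyperbolic group is always acylindrically hyperbolic.
This is true for non-elementary hyperbolic groups, groups with infinitely many ends and many relatively hyperbolic groups \cite{Gen,GH}; see \cite{SV} for more recent cases.
The general question is recorded as open in \cite{FIMSW}.
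Fournier-Facio and Wade \cite[Question 6.1]{FFW} asked the weaker question of whether such a group always has an infinite-dimensional space of $\Aut$-invariant homogeneous quasimorphisms.
Both answers are negative, even for finitely presented groups.

\begin{thm}\label{autthm}
There is a finitely presented acylindrically hyperbolic group $G$ such that $\Aut(G)$ is not acylindrically hyperbolic and every $\Aut(G)$-invariant homogeneous quasimorphism on $G$ is zero.
\end{thm}

\begin{proof}
Take $G$ from Section \ref{quot}; it is acylindrically hyperbolic by Lemma \ref{ah}.
By \eqref{twocomm}, each of its elements has the form $x^{-1}\alpha(x)y^{-1}\beta(y)$.
An invariant homogeneous quasimorphism is therefore bounded by three times its defect, so it is zero.

The center of an acylindrically hyperbolic group is finite \cite{Osin16}, so the inner automorphisms form an infinite normal subgroup of $\Aut(G)$.
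Each of them is a product of two commutators in $\Aut(G)$, and Theorem \ref{qm} applies.
\end{proof}

Our proof does not control higher finiteness properties, and it relies on a free subgroup of $Q$.
This leaves the following.

\begin{prb}
Can the group in Theorem \ref{main} have a finite classifying space?
Can the two automorphisms $\alpha,\beta$ in the proof of Theorem \ref{autthm} be replaced by a single one, with $G$ still finitely presented?
\end{prb}

\end{document}
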